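\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theoremLetter}{Theorem}
\renewcommand{\thetheoremLetter}{\Alph{theoremLetter}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}\newcommand{\MM}{\mathcal M}
\newcommand{\ZZ}{\mathcal Z}\newcommand{\EE}{\mathcal E}
\newcommand{\YY}{\mathcal Y}\newcommand{\pp}{\mathfrak p}
\newcommand{\ee}{\mathfrak e}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ht}{Ht}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\Lie}{Lie}
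\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\obs}{obs}

\title[Arithmetic Siegel--Weil in every co-rank]{Arithmetic Siegel--Weil in every co-rank\\ on exotic smooth unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the arithmetic Siegel--Weil formula for all Fourier coefficients, and in every genus up to the arithmetic dimension, on the exotic smooth integral models of unitary Shimura varieties over an imaginary quadratic field of odd discriminant. These varieties are non-compact and have arbitrarily large dimension. This answers a question of Chen, who proved the co-rank $1$ case when $2$ splits in the field. We also allow $2$ to be inert. In co-rank at least $2$ the Eisenstein coefficients contain special values of Epstein zeta functions, which we identify with the contribution of the cusps to the Green integral.
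\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chen \cite{C13,C4} proved the arithmetic Siegel--Weil formula in co-rank $1$ on exotic smooth unitary Shimura varieties of arithmetic dimension $n$, assuming that $2$ splits in the imaginary quadratic field. In \cite[\S1.3]{C4} he asks whether it holds for every $n\times n$ Hermitian matrix, and proposes a version for matrices of any size $m\le n$. We prove both statements, with $2$ split or inert.

The main ingredients are (1) an induction on co-rank which computes the heights of all special cycles, (2) an evaluation of the Green integrals, including the terms coming from the cusps, and (3) a matching computation of singular Fourier coefficients.

\subsection{Eisenstein series}
Let $F\subset\C$ be an imaginary quadratic field of odd discriminant $-D$. Write $\OO$ for its ring of integers, $\eta$ for its quadratic character, $h_F$ for its class number and $w_F=|\OO^\times|$. Fix a positive integer $n\equiv2\pmod 4$. For $0\le m\le n$ and $z=x+iy$ in the Hermitian upper half-space of genus $m$, consider
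\[
\sum_{\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)}\frac{\det(y)^s}{\det(cz+d)^n\,|\det(cz+d)|^{2s}}=\sum_{T\in\Herm_m(\Q)}E_T(y,s)\,e^{2\pi i\tr(Tz)} .
\]
The sum on the left is over $SU(m,m)(\Z)$ modulo its Siegel parabolic subgroup. Let $D_k\in\{1,D\}$ be the conductor of the primitive character $\eta^k$, and put
\begin{gather}
\lambda_k(s)=(2\pi)^{-k}\pi^{-s}D_k^{s+k-1/2}\,\Gamma(s+k)L(2s+k,\eta^k),\qquad \Pi_k=\lambda_1\cdots\lambda_k,\notag\\
\mathsf E_T(y,s)=\frac{2h_F}{w_F}\,\Pi_n(s)E_T(y,s).
\end{gather}
In the notation of \cite{C4}, with $s_0=(n-m)/2$, we have $\Pi_n(s)=\Lambda_n(s)^\circ_n$ and
\[
\mathsf E_T(y,s-s_0)=\frac{h_F}{w_F}\,\frac{2\Lambda_n(s-s_0)^\circ_n}{\Lambda_m(s)^\circ_n}\,E^*_T(y,s)^\circ_n .
\]
Set $\kappa_0=2$, and $\kappa_k=1$ for $k>0$. A prime on a function denotes its derivative in $s$.

\subsection{Arithmetic Siegel--Weil}
Let $V$ be the Hermitian space of signature $(n-1,1)$ containing a lattice which is self-dual for the trace form. Let $\MM\to\operatorname{Spec}\OO$ be the associated exotic smooth model \cite[\S6]{RSZ}. It carries Kudla--Rapoport cycles $\ZZ(T)$ \cite{KR14} and a metrized tautological bundle $\widehat\EE$. Put $\Omega=c_1(\widehat\EE^\vee)$.

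The cycle $\ZZ(T)$ depends only on the Hermitian lattice $M=\OO^m/\ker T$. Let $\Ht(M)$ be the height of its virtual class with respect to $\widehat\EE^\vee$. This is the sum of the horizontal and vertical terms in Chen's definition of the arithmetic degree. When $\ZZ(T)$ is not proper we take closures in the minimal compactification (Section \ref{sec:heights}).

For the Archimedean term we use a Green current $g_{T,y}$ made from the forms of Garcia--Sankaran; see \eqref{eq:current}. Let $\MM_{\le H}\subset\MM_\C$ be the complement of the horoballs of height $>H$ at the cusps. With $\gamma_0$ denoting Euler's constant, set
\[
\log H_0=\log(4\pi)+1+\gamma_0-\zeta_F'(0)/\zeta_F(0).
\]

\begin{theoremLetter}[Arithmetic Siegel--Weil]\label{thm:A}
Let $0\le m\le n$, $T\in\Herm_m(\Q)$ and $y\in\Herm_m(\R)_{>0}$ be arbitrary.
\begin{enumerate}
\item There are real numbers $I(T,y)$ and $a(T,y)$ such that
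\[
\int_{\MM_{\le H}}g_{T,y}\wedge\Omega^{n-m}=I(T,y)+a(T,y)\log(H/H_0)+o(1)\qquad(H\to\infty).
\]
We have $a(T,y)=0$ unless $m=n-1$ and $T$ is singular and positive semidefinite.
\item We have
\[
\widehat{\deg}\big([\widehat\ZZ(T)]\cdot\widehat c_1(\widehat\EE^\vee)^{n-m}\big)\coloneqq\Ht(M)+I(T,y)=\kappa_{n-m}^{-1}\,\mathsf E_T'(y,0).
\]
\end{enumerate}
In particular, for every $T\in\Herm_n(\Q)$ the Green integral converges as $H\to\infty$, and
\[
\widehat{\deg}\big([\widehat\ZZ(T)]\big)=\frac{h_F}{w_F}\,\frac{d}{ds}\Big|_{s=0}E^*_T(y,s)^\circ_n .
\]
\end{theoremLetter}

The main theorem of \cite{C4} is the case where $T$ has rank $n-1$ and $2$ splits. Theorem \ref{thm:A} shows that the whole generating series of arithmetic degrees is a non-holomorphic Hermitian modular form of weight $n$ and full level.

Most of the work goes into the following height formula. Here $W^*_{M,p}$ is the normalized local Whittaker function of \cite[\S4.3]{C4}.

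\begin{theoremLetter}[Heights of special cycles]\label{thm:B}
For every positive definite Hermitian $\OO$-lattice $M$ of rank $n-d$, with $0\le d\le n$, we have
\[
\Ht(M)=\frac{(-1)^d}{\kappa_d}\,\frac{2h_F}{w_F}\,\frac{d}{ds}\Big|_{s=0}\Big(\Pi_d(s)\prod_pW^*_{M,p}(s+d/2)\Big).
\]
In particular, the arithmetic volume of $\MM$ is $\frac{2h_F}{w_F}\Pi_n'(0)$.
\end{theoremLetter}

Formulas of this kind were conjectured by Kudla \cite{Ku04}. For nonsingular $n\times n$ matrices, the local identities are due to Liu \cite{Liu} at infinity, and to Li--Zhang \cite{LZ} and Li--Liu \cite{LL} at odd primes. Garcia--Sankaran \cite{GS} treat the Archimedean part for all $T$ on compact Shimura varieties. Bruinier--Howard \cite{BH} and Guo \cite{Guo} compute arithmetic volumes and heights of special divisors on other unitary models. H\"ormann \cite{Ho} has results in the orthogonal case, up to contributions of bad primes. Formulas for the whole generating series were known for curves, beginning with \cite{KRY}, and were recently proved for the product of two modular curves by Chen--Zhu \cite{CZ}.

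Our proof uses the local theorems of \cite{LZ,LL} at odd primes, and the normalizations and mass formulas of \cite{C4}. It does not use the co-rank $1$ theorem.

\begin{remark}
Chen's question leaves open the choice of current and compactification, and our choices are part of the answer. The Green integral is an improper integral, and we do not claim that it converges absolutely. For $m=n-1$ it must be regularized, by a constant $H_0$ which depends only on $F$. We keep the assumption that $D$ is odd, under which $\MM$ is defined in \cite{C4}, and we do not treat other CM fields.
\end{remark}

\subsection{Sketch}
Let $\delta(M)$ be the difference of the two sides of Theorem \ref{thm:B}. We restrict a Borcherds product to the cycle attached to $M$, after dividing by the equations of the special divisors that contain it. This gives a linear relation among the heights attached to the lattices $M+\OO x$. The Archimedean term of the relation is computed by a Fourier--Jacobi coefficient of the Eisenstein series. It follows that $\sum_x\delta(M+\OO x)q^{(x,x)}$ is quasi-modular of weight $n$. If $\delta$ vanishes on all larger lattices, this series is $\delta(M)$ times the theta series of $M$. That theta series has weight less than $n$, so $\delta(M)=0$.

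When $2$ is inert, the case of rank $n$ also needs proof. We obtain it from the same relation with auxiliary level structure. For Theorem \ref{thm:A}, it then remains to compute the Green integral and the singular Fourier coefficients directly.

\subsection{Outline}
Part \ref{part:Eis} is analytic. It treats singular Fourier coefficients in Section \ref{sec:singular} and Fourier--Jacobi coefficients in Section \ref{sec:FJ}. Part \ref{part:SW} computes Green integrals in Section \ref{sec:green}, sets up heights in Section \ref{sec:heights}, and derives the linear relations in Section \ref{sec:borcherds}. The main theorems are proved in Section \ref{sec:main}.

\part{Eisenstein series}\label{part:Eis}

\section{Setup}

\subsection{Lattices}\label{ssec:lattices}
A \emph{lattice} is a projective $\OO$-module $M$ of finite rank with a nondegenerate $F$-valued Hermitian form. We write $Q(x)=(x,x)$, and $M^*$ for the dual under the trace form. We call $M$ \emph{integral} if $M\subseteq M^*$. Since $D$ is odd, this means $Q(M)\subseteq\Z$. We always put
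\[
r=\operatorname{rank}M,\qquad d=n-r .
\]
Determinants are taken in a basis of $M_\R$ for which $M$ has the covolume of $\OO^r$. We use this convention for any projective module with a Hermitian form on its realification.

Given $T$ and $y$ of size $m$, give $\C^m$ the norm with Gram matrix $y^{-1}$. Let $P=\ker T\cap\OO^m$ with this norm, and put $Y=1/\det P$. Let $M=\OO^m/P$, with the form induced by $T$. Let $S$ be the matrix of $T$ in an orthonormal basis of $P_\R^\perp\cong M_\R$. For example, if $T=\operatorname{diag}(0,T^\flat)$ and $y=\operatorname{diag}(y^\#,y^\flat)$, then $Y=\det y^\#$ and $S=\sqrt{y^\flat}\,T^\flat\sqrt{y^\flat}$.

We write $e_l(X)$ for the $l$-th elementary symmetric function of the eigenvalues of $X$. Unless stated otherwise, additive Haar measures are self-dual, as in \cite{C4}.

\subsection{Local Whittaker functions}
We recall what we need from \cite[\S\S4--6]{C4}. Let $b(M,\sigma)$ be the Siegel series of $M$. This Dirichlet series does not depend on $n$. At an even integer $\sigma\ge0$, its Euler factor at $p$ is the density of representations of $M_p$ by the self-dual lattice of rank $\sigma$. Put
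\begin{align}
a_n(M,s)&=\frac{(-2\pi i)^{nr}\pi^{rs}|\det M|^{s+n-r}}{(2\pi\sqrt D)^{r(r-1)/2}\prod_{j=0}^{r-1}\Gamma(s+n-j)}\;b(M,n+2s),\label{eq:an}\\
A(M,s)&=\frac{2h_F}{w_F}\Pi_n(s)a_n(M,s)=\frac{2h_F}{w_F}(-1)^d\,\Pi_d(s)\prod_pW^*_{M,p}(s+d/2).\label{eq:A}
\end{align}
The last equality holds because $\Lambda_n(s)^\circ_n/\Lambda_r(s+d/2)^\circ_n=(-1)^d\Pi_d(s)$. The product over $p$ is entire, and it vanishes unless $M$ is integral. Theorem \ref{thm:B} says that $\Ht(M)$ equals
\[
\partial A(M)\coloneqq\kappa_d^{-1}A'(M,0).
\]

Suppose $M$ is positive definite, $n'\equiv0\pmod4$ and $n'\ge r$. The classical Siegel--Weil formula \cite[\S1.2]{C4} reads
\begin{equation}\label{eq:classical}
\sum_N\frac{\#\{\text{isometric maps }M\to N\}}{|\Aut N|}=\frac{2}{\kappa_{n'-r}}\,\Pi_{n'}(0)\,a_{n'}(M,0),
\end{equation}
where $N$ runs over the positive definite self-dual lattices of rank $n'$. The formula is ad\`elic, so $M$ need not be free.

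For $b\in\Herm_r(\R)$ and $t>0$, put
\[
F_s(t,b)=t^{rs}\det(t-ib)^{-n-s}\det(t+ib)^{-s},\qquad
\Gamma_r(s)=(2\pi)^{r(r-1)/2-nr}\pi^{-rs}\prod_{j=0}^{r-1}\Gamma(s+n-j).
\]
For nonsingular $S$, the function $\omega(S,s)\coloneqq W^*_{S,\infty}(s+d/2)^\circ_n$ is the continuation in $s$ of
\begin{equation}\label{eq:omega}
\omega(tS,s)\,e^{-2\pi t\tr S}=\Gamma_r(s)\,|\det S|^{-s-d}\int F_s(t,b)\,e^{-2\pi i\tr(Sb)}\,db .
\end{equation}
It is entire in $s$ when $r\le n$, and by \cite[Theorems 3.1 and 4.2]{Sh}
\begin{equation}\label{eq:limit}
\omega(S,0)=1_{S>0},\qquad\lim_{t\to\infty}\omega(tS,s)=1_{S>0}\quad\text{locally uniformly in }s.
\end{equation}
By analytic continuation, \eqref{eq:omega} holds wherever $\Gamma_r(s)$ is finite, as an identity of distributions on the nonsingular $S$. For nonsingular $T$ we have $\mathsf E_T(y,s)=A(M,s)\omega(S,s)$.

We will use the following Gaussian integral, for $l\le k$ and $B$ with positive definite Hermitian part:
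\begin{equation}\label{eq:gauss}
\int_{M_{k,r}(\C)}e_l(2\pi x^*x)\,e^{-2\pi\tr(Bx^*x)}\,dx=\frac{k!}{(k-l)!}\,e_l(B^{-1})\det(B)^{-k}.
\end{equation}
For diagonal $B>0$ this is the formula for the expected Gram determinant of $l$ Gaussian vectors. The general case follows by unitary invariance and analytic continuation.

\begin{lemma}\label{lem:minus1}
Suppose $d\ge2$, and put $\mathsf p(S)=\sum_{l=0}^r(-1)^l(n-2-l)!\,e_l(4\pi S)$. Then
\[
\omega(S,-1)=1_{S>0}\cdot\frac{(-1)^r\,\mathsf p(S)}{\Gamma(d-1)\det(4\pi S)}.
\]
\end{lemma}
\begin{proof}
With $B=1-ib$ we have $F_{-1}(1,b)=(-1)^r\sum_l(-2)^le_l(B^{-1})\det(B)^{2-n}$. Apply \eqref{eq:gauss} with $k=n-2$. The image of $dx$ under $x\mapsto x^*x$ is a constant times $1_{S>0}\det(S)^{d-2}dS$. By Fourier inversion and \eqref{eq:omega}, $\omega(S,-1)$ is a constant times $1_{S>0}\,\mathsf p(S)/\det S$. The constant is fixed by \eqref{eq:limit}.
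\end{proof}

\section{Singular Fourier coefficients}\label{sec:singular}

Let $P,Y,M,S$ be attached to $(T,y)$. Give $P^\vee=\Hom(P,\OO)$ the dual norm. Let
\[
\mathcal G_j(\sigma)=\sum_{P'}(\det P')^{-\sigma},
\]
summed over the saturated submodules $P'\subseteq P^\vee$ of rank $j$. In each ideal class choose an ideal, and rescale it by a positive real number to get $\ee\subset\C$ with the covolume of $\OO$. Put
\[
Z_P(\sigma)=\zeta_F(\sigma)\,\mathcal G_1(\sigma)=\frac1{w_F}\sum_{\ee}\ \sum_{0\ne\alpha\in\Hom(P,\ee)}\|\alpha\|^{-2\sigma}.
\]
This is a sum of Epstein zeta functions, and it is zero if $P=0$. Otherwise its only pole is a simple one at $\sigma=\operatorname{rank}P=m-r$. We write $\CT$ for the constant term of a Laurent series.

Put $\mathcal W(s)=\omega(S,s)\prod_pW^*_{M,p}(s+d/2)$, an entire function. For $d\le1$ set $B(T,y)=0$. For $d\ge2$ set
\begin{align}
\beta_d&=(-8\pi^2)^{1-d}\,\Gamma(d-1)^2D^{d-3/2}D_d^{1/2}\,\Pi_{d-2}(0),\notag\\
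Z_P^\natural(H)&=\CT_{\sigma=d-1}\Big[Z_P(\sigma)\frac{\Gamma(\sigma)}{\Gamma(d-1)}\Big(\frac{H}{4\pi e}\Big)^{\sigma-d+1}\Big],\notag\\
B(T,y)&=\frac{2h_F}{\kappa_{d-2}\,w_F}\,\beta_d\,Z^\natural_P(H_0)\,\mathcal W(-1).\label{eq:B}
\end{align}
If $m\ne n-1$, then $Z_P^\natural(H)=Z_P(d-1)$.

\begin{lemma}\label{lem:poles}
Suppose $P$ has rank $d$ and $1\le j\le d/2$. Then $\mathcal G_j$ is holomorphic at $\sigma=d-j$, and it vanishes there if $2j=d$.
\end{lemma}
\begin{proof}
This is known; compare \cite{GiS}. We recall the classical argument with invariant differential operators. Let $\xi_F$ be the completed zeta function. Up to a nowhere vanishing factor, $\mathcal G_j(\sigma)\prod_{i=0}^{j-1}\xi_F(\sigma-i)$ equals
\[
\int_{GL_j(F)\backslash GL_j(\mathbb A_F)}\ \sum_{X\in M_{j,d}(F),\ \operatorname{rank}X=j}\phi(gX)\,|\det g|^\sigma\,dg ,
\]
where $\phi$ is a Gaussian times the indicator function of a lattice.

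The Capelli operator $\sum_I\det(X_I)\det(\partial_I)$, summed over maximal minors, is central in the enveloping algebra of $GL_j(\C)$. It multiplies the integral by $\prod_i(i-\sigma)$, and the functions it produces vanish on matrices of rank $<j$. Its conjugate under the Fourier transform is also central, and multiplies the integral by $\prod_i(i-d+\sigma)$. After applying both operators, Poisson summation has no terms of rank $<j$. Hence
\[
\mathcal G_j(\sigma)\prod_{i=0}^{j-1}(\sigma-i)(d-\sigma-i)\,\xi_F(\sigma-i)
\]
is entire. At $\sigma=d-j$ no factor of the product vanishes, and one has a pole if $2j=d$.
\end{proof}

\begin{proposition}\label{prop:singular}
For all $m\le n$ and all $T$, the function $\mathsf E_T(y,s)$ is holomorphic at $s=0$, and
\[
\kappa_{n-m}^{-1}\,\mathsf E'_T(y,0)=\kappa_d^{-1}\,\frac d{ds}\Big|_{s=0}\big(Y^sA(M,s)\,\omega(S,s)\big)+B(T,y).
\]
\end{proposition}
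\begin{proof}
This is clear for nonsingular $T$. In Steps 1 and 2 we take $m=n$ and $d\ge1$.

(\textit{Step 1: Unfold}) Put $\epsilon_k=(-1)^{k(k-1)(n-k-1)/2}$. We claim that
\begin{gather}
\mathsf E_T(y,s)=\frac{2h_F}{w_F}\sum_{j=0}^dC_j(s)\,Y^s\,\mathcal G_j(d-j+2s)\,\mathcal W(s-j),\label{eq:expansion}\\
C_j(s)=(-1)^d\epsilon_r\epsilon_{r+j}\,\Pi_{d-j}(s)\prod_{k=d-j+1}^d\lambda_k(j-d-s).\notag
\end{gather}
Conjugate $T$ over $F$ to $\operatorname{diag}(0,T^\flat)$ and work ad\`elically, as in \cite[\S9.1]{C4}. By the Bruhat decomposition (\cite[Lemma 2.4]{KRa}, \cite[Lemma 5.4]{GS}), the Fourier coefficient is a sum over $0\le j\le d$. To form the $j$-th term, restrict the section to $U(r+j,r+j)$, where its parameter is $u=s+(d-j)/2$. Apply the partial intertwining operator $U$, which gives a section on $U(r,r)$ with parameter $u-j/2$. Then take the $T^\flat$-th coefficient and sum over a Grassmannian of $GL_d(F)$.

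In the classical normalization, the summand transforms under $GL_{d-j}\times GL_j$ by $|\det|^s\boxtimes|\det|^{j-d-s}$. So the sum over the Grassmannian gives $Y^s\mathcal G_j(d-j+2s)$. Our section is spherical or of scalar weight at each place, so $U$ acts by a scalar. The full intertwining operator $\mathsf M_k$ in genus $k$ acts by $\epsilon_k\Lambda_k(-u)/\Lambda_k(u)$, by the functional equation in \cite[\S6.1]{C4}. Also $\mathsf M_r\circ U$ is $\mathsf M_{r+j}$ followed by restriction \cite[Lemma 5.5]{GS}. Therefore
\[
C_j(s)=\epsilon_r\epsilon_{r+j}\,\frac{\Lambda_n(s)}{\Lambda_{r+j}(u)}\,\frac{\Lambda_{r+j}(-u)}{\Lambda_r(-u+j/2)},
\]
which is the stated expression.

(\textit{Step 2: Orders of vanishing}) The terms of \eqref{eq:expansion} have distinct degrees of homogeneity in the norm on $P$. Since $\mathsf E_T(y,s)$ is odd in $s$, the term $d-j$ at $s$ is minus the term $j$ at $-s$.

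The factor $\lambda_{d-j+i}(j-d-s)$ contains $L(i+j-d-2s,\eta^{d-j+i})$. This has a trivial zero at $s=0$ when $i<d-j$. So $C_j$ vanishes to order at least $\min(j,d-j-1)$ for $j<d$. By Lemma \ref{lem:poles}, the terms with $2\le j\le d/2$ are $O(s^2)$, and hence so are all terms with $2\le j\le d-2$. The terms $j=0$ and $j=d$ give the first summand in the proposition.

Now let $d\ge2$. We have $\epsilon_r\epsilon_{r+1}=-(-1)^{\lfloor d/2\rfloor}$. The functional equation of $L(s,\eta^d)$ gives
\[
\lambda_d(1-d-s)=(-1)^{\lfloor d/2\rfloor}s\,(4\pi)^{1-d}D_d^{d-1}\,\Gamma(d-1)L(d-1+2s,\eta^d)\,(1+O(s)).
\]
Since $D_{d-1}D_d=D$, we get $C_1(s)=s\,\beta_d\,\zeta_F(d-1+2s)(1+O(s))$. So the terms $j=1$ and $j=d-1$, which are a single term if $d=2$, give $B(T,y)$.

(\textit{Step 3: Descend in $m$}) Let $T$ be singular of size $m<n$, so that $d\ge2$. Assume the result in size $m+1$. Put $T_1=\operatorname{diag}(0,T)$ and
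\[
y_1=\begin{pmatrix}1&c\\0&1\end{pmatrix}\begin{pmatrix}t&0\\0&y\end{pmatrix}\begin{pmatrix}1&0\\c^*&1\end{pmatrix},\qquad c\in(\C/\OO)^m .
\]
The data attached to $(T_1,y_1)$ are $P_1=\OO\oplus P$, $tY$, $M$ and $S$. Averaging over $c$ computes a constant term along the parabolic with Levi factor $GL_1\times U(m,m)$. This gives
\[
\int\mathsf E_{T_1}(y_1,s)\,dc=t^s\,\mathsf E_T(y,s)+t^{m+1-n-s}\,\mathsf E^\dagger(s),
\]
with $\mathsf E^\dagger$ independent of $t$. If $m=n-1$, oddness in $s$ gives $\mathsf E^\dagger(s)=-\mathsf E_T(y,-s)$. Separating the $\alpha$ which vanish on $\OO\subset P_1$ from the others, we also find
\[
\int Z_{P_1}(\sigma)\,dc=Z_P(\sigma)+\frac{(2\pi/\sqrt D)^k}{Y}\,\frac{\Gamma(\sigma-k)\,\zeta_F(\sigma-k)}{\Gamma(\sigma)}\,t^{k-\sigma},\qquad k=m-r .
\]

Average the identity for $T_1$ over $c$, and compare the coefficients of $t^0(\log t)^i$. Those with $i\ge2$ show that $\mathsf E_T$ has no pole at $s=0$. The one with $i=0$ is the identity for $T$, provided that the second term in the last display contributes nothing to it. This is clear if $k<d-1$. If $k=d-1$, it follows from the choice of $H_0$, because
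\[
\Gamma(x)\,\zeta_F(x)\,(H_0/4\pi e)^x=\zeta_F(0)\,x^{-1}+O(x).\qedhere
\]
\end{proof}

\section{Fourier--Jacobi coefficients}\label{sec:FJ}

Let $M$ be positive definite and integral, with $d\ge1$. Write $v=\operatorname{Im}\tau$ and $q=e^{2\pi i\tau}$. For $\mu\in M^*/M$ put $\theta_\mu=\sum_{b\in\mu}q^{Q(b)}$, and write $\theta_M=\theta_0$. Let $\rho$ be the dual of the Weil representation of $SL_2(\Z)$ by which the vector $(\theta_\mu)$ transforms.

For $u\in\Z-Q(\mu)$, define the integral lattice
\[
M_{\mu,u}=M+\OO(\mu+w_u).
\]
Here $w_u$ is a new vector of norm $u$ orthogonal to $M$ if $u\ne0$, and $w_0=0$. Put $M_\mu=M_{\mu,0}$.

Let $k\equiv r\pmod2$, and let $\mathbf a=(\mathbf a_\mu)$ be an even vector supported on the $\mu$ with $Q(\mu)\in\Z$. Put
\[
\Eis_k(\tau,s;\mathbf a)=\sum_{\gamma\in\Gamma_\infty\backslash SL_2(\Z)}(v^s\mathbf a)|_{k,\rho}\gamma ,
\]
where $\Gamma_\infty$ is the group of upper triangular matrices. Define
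\[
G(\tau,s)=\Eis_d(\tau,s;\mathbf a(s)),\qquad\mathbf a_\mu(s)=[M_\mu:M]^{-s}A(M_\mu,s),
\]
and write its components as $G_\mu=\sum_uG_{\mu,u}(v,s)q^u$. Let $\omega_d(u,s)$ be the function \eqref{eq:omega} for $1\times1$ matrices, with the weight $n$ replaced by $d$. We will use the following elementary fact:
\begin{equation}\label{eq:const}
\text{a form of weight $k$ and type $\rho$ depending only on $v$ is constant, and is zero if $k\ne0$.}
\end{equation}

The next proposition is an explicit case of the principle that Fourier--Jacobi coefficients of Eisenstein series are again Eisenstein series \cite{Ik}.

\begin{proposition}\label{prop:FJ}
For $u\ne0$ we have $G_{\mu,u}(v,s)=A(M_{\mu,u},s)\,\omega_d(uv,s)$. The function $G$ is holomorphic at $s=0$, and as $v\to\infty$,
\[
\kappa_{d-1}^{-1}\,G'_{\mu,u}(v,0)=o(1)+\begin{cases}\partial A(M_{\mu,u})&u>0,\\ \mathbf a_\mu'(0)+\mathbf a_\mu(0)\log v&u=0,\\0&u<0.\end{cases}
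\]
\end{proposition}
\begin{proof}
For $u\ne0$, the usual unfolding gives
\[
G_{\mu,u}(v,s)=\frac{(-2\pi i)^d\pi^s|u|^{s+d-1}}{\Gamma(s+d)}\,\omega_d(uv,s)\sum_\nu\mathbf a_\nu(s)\,K_{\mu\nu}(u,d+2s).
\]
Here $K_{\mu\nu}(u,\sigma)=\sum c^{-\sigma}\rho(\gamma^{-1})_{\mu\nu}\,e^{2\pi iu c'/c}$, summed over $c\ge1$ and $c'\in(\Z/c)^\times$, where $\gamma$ has bottom row $(c,c')$. We have $\det M_{\mu,u}=u\det M$ and $\det M_\nu=\det M/[M_\nu:M]$. By \eqref{eq:an}, the first claim is equivalent to
\begin{equation}\label{eq:dirichlet}
\frac{(-i)^r}{D^{r/2}\det M}\,b(M_{\mu,u},\sigma)=\sum_\nu[M_\nu:M]^{r-\sigma}\,b(M_\nu,\sigma)\,K_{\mu\nu}(u,\sigma-r),\qquad\sigma=n+2s .
\end{equation}

Both sides are Dirichlet series in $\sigma$ which do not involve $n$. So it suffices to prove \eqref{eq:dirichlet} at all large integers $\sigma=n'\equiv0\pmod4$. Each Dirichlet coefficient is a periodic function of $u$, so we may also assume $u>0$. We must then show that the vector with components $\sum_{u\ge0}a_{n'}(M_{\mu,u},0)q^u$ is the holomorphic Eisenstein series of weight $n'-r$ with the same constant term.

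By \eqref{eq:classical}, this vector is a weighted sum, over pairs $(N,\iota\colon M\to N)$, of the theta series
\[
\sum_{w\perp\iota(M),\ \iota(\mu)+w\in N}q^{Q(w)} .
\]
These pairs form full orbits under the finite ad\`elic unitary group of $\iota(M)^\perp$. The Siegel--Weil formula in genus $1$ for that group \cite{We} proves the first claim.

By \eqref{eq:const}, $G$ has no pole at $s=0$. The limits for $u\ne0$ follow from \eqref{eq:limit}. The constant term of $G$ is $v^s\mathbf a(s)+v^{1-d-s}\mathbf a^\dagger(s)$ for some $\mathbf a^\dagger$, which settles $d\ge2$.

If $d=1$, the local functional equations \cite[\S5]{C4} give $A(M_{\mu,u},-s)=-\operatorname{sgn}(u)A(M_{\mu,u},s)$ and $\omega_1(u,-s)=\operatorname{sgn}(u)\,\omega_1(u,s)$ for $u\neq0$. By \eqref{eq:const}, $G$ is odd in $s$. Hence $\mathbf a^\dagger(s)=-\mathbf a(-s)$, which accounts for the factor $\kappa_0=2$.
\end{proof}

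\part{Siegel--Weil}\label{part:SW}

\section{Green integrals}\label{sec:green}

\subsection{Currents}
Let $\mathcal D$ be the space of negative lines in $V_\R$. The orbifold $\MM_\C$ is the product of a finite groupoid of cardinality $h_F/w_F$ with $\coprod_L[\Aut(L)\backslash\mathcal D]$. Here $L$ runs over the isomorphism classes of self-dual lattices in $V$, which form one genus. All integrals are orbifold integrals. By \cite[\S8.2]{C4},
\begin{equation}\label{eq:volume}
\int_{\MM_\C}\Omega^{n-1}=-\frac{2h_F}{w_F}\,\Pi_n(0).
\end{equation}

For $x\in V_\R$ and $z\in\mathcal D$, let $R(x,z)\ge0$ be minus the norm of the projection of $x$ to $z$. If $\ell\subset V$ is an isotropic line and $L\cap\ell=\mathfrak a e$, the height at the corresponding cusp is $h(z)=(N(\mathfrak a)R(e,z))^{-1}$. For large $H$ the horoballs $\{h>H\}$ are disjoint, and removing them gives $\MM_{\le H}$.

For a vector $x$ and a $k$-tuple $\underline x$, put
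\begin{gather*}
\varphi(x)=e^{-4\pi R}\Big(\Omega+2i\,\frac{\partial R\wedge\bar\partial R}{R}\Big),\qquad R=R(x,\cdot),\qquad\varphi(0)=\Omega,\\
\nu(\underline x)=\sum_{i}e^{-4\pi R(x_i,\cdot)}\bigwedge_{j\ne i}\varphi(x_j),\qquad
\xi(\underline x)=\int_1^\infty\nu(\sqrt t\,\underline x)\,\frac{dt}t .
\end{gather*}
Here $\varphi(x)$ is the smooth form of Kudla--Millson. If $\underline x$ is linearly independent, $\xi(\underline x)$ is the Green form of Garcia--Sankaran \cite{GS} for $\mathcal D(\underline x)=\{z:z\perp\underline x\}$.

Use the notation of Section \ref{ssec:lattices}. Choose an orthonormal basis of $\C^m$ whose last $r$ vectors span $P_\R^\perp$. For a linear map $x\colon\OO^m\to L$ with Gram matrix $T$, let $\underline x$ be the image of this basis, and let $\underline x^\flat$ consist of its last $r$ entries. Define
\begin{equation}\label{eq:current}
g_{T,y}=\sum_{x(P)=0}\xi(\underline x^\flat)\wedge\Omega^{m-r}\;-\;\log Y\cdot\delta_{\ZZ(T)_\C}\wedge\Omega^{m-r-1}\;+\sum_{x(P)\ne0}\xi(\underline x).
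\end{equation}
The middle term is absent if $m=r$. The last sum is smooth, because $\mathcal D(\underline x)$ is empty when $x(P)\ne0$. So $dd^cg_{T,y}+\delta_{\ZZ(T)_\C}\wedge\Omega^{m-r}$ is smooth, which is Chen's modified Green equation.

Let $Q^+$ and $-Q^-$ be the Gram matrices of the projections of a $k$-tuple $\underline x$ to $z^\perp$ and to $z$. At the point $z$, the form $\frac i{2\pi}\partial R\wedge\bar\partial R/R$ is the rank one form attached to the projection of $x$ to $z^\perp$, in a frame which is orthonormal for $-\Omega$. Expanding the wedge products gives
\begin{gather}
\bigwedge_j\varphi(x_j)\wedge\Omega^{n-1-k}=\Big(\sum_{l\le k}\phi_l\Big)\Omega^{n-1},\qquad
\nu(\underline x)\wedge\Omega^{n-k}=\Big(\sum_{l<k}(k-l)\phi_l\Big)\Omega^{n-1},\label{eq:top}\\
\phi_l=(-1)^l\,\frac{(n-1-l)!}{(n-1)!}\,e_l(4\pi Q^+)\,e^{-4\pi\tr Q^-},\notag
\end{gather}
for $k\le n-1$ and $k\le n$ respectively.

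\subsection{Nondegenerate tuples}
For positive definite $M$ with $d\ge1$, let $\ZZ(M)_\C$ be the space of points of $\MM_\C$ together with an isometric map $M\to L\cap z^\perp$. Put $\vol(M)=\int_{\ZZ(M)_\C}\Omega^{d-1}$.

The following proof is an explicit form of the method of \cite{GS}. For $d\le1$ it gives the same values as the star products used in \cite{Liu,C13}.

\begin{proposition}\label{prop:nondeg}
\begin{enumerate}
\item If $M$ is positive definite and $d\ge1$, then $\vol(M)=-A(M,0)$.
\item For every $M$ we have, with absolute convergence,
\[
\int_{\MM_\C}\sum_{x(P)=0}\xi(\underline x^\flat)\wedge\Omega^{d}=\kappa_d^{-1}A(M,0)\,\omega'(S,0).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
For $r=0$ this is \eqref{eq:volume}, so let $r\ge1$. Let $\phi$ be a $U(V_\R)$-invariant function on $V_\R^r\times\mathcal D$. Let $Q_*\phi$ be the density of the push-forward of $\phi(\cdot,z)\,d\underline x$ under the Gram matrix map, and put
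\[
O(\phi,S)=(-1)^r\,\Gamma_r(0)\,|\det S|^{-d}\,(Q_*\phi)(S).
\]
Siegel's formula states that
\begin{equation}\label{eq:siegel}
\int_{\MM_\C}\sum_{x\colon M\to L}\phi(\underline x^\flat,z)\,\Omega^{n-1}=-\kappa_d^{-1}A(M,0)\,O(\phi,S)
\end{equation}
whenever $O(|\phi|,S)$ is finite; see \cite{We,Ich} and \cite[\S7]{C4}. Indeed, by Witt's theorem and the Hasse principle, the integral unfolds to the total volume \eqref{eq:volume}, times the ratio $\kappa_d^{-1}$ of the Tamagawa numbers of $U(M^\perp)$ and $U(V)$, times the product of the local densities.

By \eqref{eq:gauss},
\[
\int\phi_l\,e^{-2\pi\tr((1-ib)(Q^+-Q^-))}\,d\underline x=(-2)^l\,e_l\big((1-ib)^{-1}\big)\det(1-ib)^{1-n}\det(1+ib)^{-1}.
\]
Now use $1-2(1-ib)^{-1}=-\frac{1+ib}{1-ib}$. For $\tilde\varphi=\sum\phi_l$ and $\tilde\nu=\sum(r-l)\phi_l$, the same integral is respectively
\[
(-1)^r\det(1-ib)^{-n}\qquad\text{and}\qquad(-1)^{r-1}\det(1-ib)^{-n}\tr\frac{1-ib}{1+ib}.
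\]
The first expression is $(-1)^rF_0(1,b)$, so $O(\tilde\varphi,S)=\omega(S,0)$. Part (1) follows from \eqref{eq:siegel} and the Thom property of the Kudla--Millson form \cite{KM}.

Let $\nabla=\partial_t-i\partial_1$, where $\partial_1$ differentiates $b$ in the direction of the identity matrix. Then $\nabla(t-ib)=0$ and $\nabla(t+ib)=2$. So $\nabla$ corresponds to $\partial_t$ acting on $\omega(tS,s)$ in \eqref{eq:omega}, and $\nabla F_s=-sF_s\tr\frac{1-ib}{1+ib}$ at $t=1$. Differentiating at $s=0$ and inverting the Fourier transform gives
\[
O(\tilde\nu,tS)=t\,\partial_t\,\omega'(tS,0).
\]
Integrate against $dt/t$ over $[1,\infty)$. Part (2) follows from \eqref{eq:limit} and \eqref{eq:siegel}.

It remains to check absolute convergence. If $S$ is not positive definite, then $\tr Q^-$ is bounded away from $0$ on the fiber over $S$, so the integrand decays exponentially in $t$. If $S>0$, the fiber is empty unless $r\le n-1$. In that case the fiber measure has density a constant times $\det(S+Q^-)^{n-1-r}$ in the projection $\underline x^-\in\C^r$ of $\underline x$ to $z$. Only $l\le r-1$ occurs in $\tilde\nu$, so the integral of $|\tilde\nu(\sqrt t\,\underline x)|$ over the fiber is $O(1/t)$.
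\end{proof}

\subsection{The cusps}

\begin{proposition}\label{prop:cusps}
As $H\to\infty$, we have
\[
\int_{\MM_{\le H}}\sum_{x(P)\ne0}\xi(\underline x)\wedge\Omega^{n-m}=B(T,y)+a(T,y)\log(H/H_0)+o(1),
\]
where $a(T,y)=0$ unless $m=n-1$ and $T$ is singular and positive semidefinite.
\end{proposition}
\begin{proof}
If $x(P)\ne0$, then $x(P)$ spans an isotropic line $\ell$, and the image of $x$ lies in $\ell^\perp$. This forces $P\ne0$, $S>0$ and $d\ge2$. If one of these conditions fails, then also $B(T,y)=0$, by its definition and Lemma \ref{lem:minus1}. So assume that all three hold.

Group the terms by $\ell$ and unfold. We may then truncate only at the cusp $\ell$. Indeed, the computation below shows that the terms attached to $\ell$ are absolutely integrable on each region $\{h\le H_1\}$ modulo the stabilizer of $\ell$. The other horoballs lie in one such region, and they shrink to the empty set.

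(\textit{Step 1: Count cusps}) Let $\mathfrak d$ be the different of $F$. We can write
\[
L=\ee\,e\oplus N\oplus\mathfrak d^{-1}\ee\,e',
\]
where $e\in\ell_\R$ and $e'$ are isotropic, $(e,e')=1$, and $N$ is positive definite and self-dual of rank $n-2$. Isomorphism classes of pairs $(L,\ell)$ correspond in this way to pairs $(\ee,N)$.

Use coordinates $z=\C(\tau e+w+e')$ with $w\in N_\R$, so that $h=-2\operatorname{Re}\tau-Q(w)$. The stabilizer of $\ell$ in $\Aut(L)$ is an extension of $\OO^\times\times\Aut N$ by a Heisenberg group. The center of the Heisenberg group translates $\operatorname{Im}\tau$ by $\sqrt D\,\Z$. Its quotient translates $w$ by a lattice of Lebesgue covolume $(D/2)^{n-2}$. We have $\Omega=\frac i{2\pi}\partial\bar\partial\log h$. So, modulo the Heisenberg group, $\Omega^{n-1}$ pushes forward to
\[
-(n-1)!\,(2\pi)^{1-n}D^{n-3/2}\,h^{-n}\,dh .
\]

(\textit{Step 2: Average over horospheres}) A map $x$ determines an isometric map $\iota\colon M\to N$ and a nonzero $\alpha=x|_P\in\Hom(P,\ee)$. The maps $x$ with given $(\iota,\alpha)$ form a torsor under $\Hom(M,\ee)$, a lattice of Lebesgue covolume $(\sqrt D/2)^r\det S/\det M$. We have
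\[
Q^-=\zeta^*\zeta/h,\qquad Q^+=\operatorname{diag}(0,S)+Q^-,
\]
where $\zeta=(\alpha,\zeta^\flat)$ is the row vector of pairings of $\tau e+w+e'$ with $\underline x$. Summing over the torsor and averaging over $w$ amounts to integrating over $\zeta^\flat\in\C^r$ and dividing by the covolume.

The Gaussian $e^{-4\pi|\zeta^\flat|^2/h}$ has Lebesgue integral $(h/4)^r$. Put $\varrho=4\pi\|\alpha\|^2/h$. Since $Q^-$ has rank one, the Gaussian mean of $e_l(4\pi Q^+)$ is $e_l(4\pi S)+(\varrho+r-l+1)\,e_{l-1}(4\pi S)$. Let $\mathsf p_l=(-1)^l(n-2-l)!\,e_l(4\pi S)$, and let $\mathsf n(M)$ be the left side of \eqref{eq:classical} for $n'=n-2$. By \eqref{eq:top}, the truncated integral is, up to $o(1)$,
\begin{equation}\label{eq:cuspint}
-\frac{h_F}{w_F}\,\mathsf n(M)\,\frac{(2\pi)^{1-n}D^{n-3/2}\det M}{(2\sqrt D)^r\det S}\cdot J,\qquad
J=\frac1{w_F}\sum_{\ee}\sum_{\alpha\ne0}\int_0^H\psi\Big(\frac{4\pi\|\alpha\|^2}h\Big)\frac{dh}{h^d},
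\end{equation}
where
\[
\psi(\varrho)=\sum_{l=0}^r\mathsf p_l\int_1^\infty t^{l-r}\big[(m-l)(n-1-l)-(m-l-1)(t\varrho+r-l)\big]e^{-t\varrho}\,\frac{dt}t .
\]

(\textit{Step 3: Mellin inversion}) For $\operatorname{Re}\sigma>0$, the Mellin transform of $\psi$ is $\Gamma(\sigma)\Xi(\sigma)$, where
\[
\Xi(\sigma)=\sum_{l=0}^r\mathsf p_l\Big[\frac{(m-l)(n-1-l)}{\sigma+r-l}-(m-l-1)\Big].
\]
Hence
\[
J=\frac1{2\pi i}\int_{\operatorname{Re}\sigma=d+1}\Gamma(\sigma)\,\Xi(\sigma)\,(4\pi)^{-\sigma}Z_P(\sigma)\,\frac{H^{\sigma-d+1}}{\sigma-d+1}\,d\sigma .
\]
Move the contour to $\operatorname{Re}\sigma=d-3/2$, where the integral is $O(H^{-1/2})$. We have $\Xi(d-1)=\mathsf p(S)$. There are three cases.
\begin{itemize}
\item If $m\le n-2$, the contour does not cross the pole of $Z_P$.
\item If $m=n-1$, that pole is at $d-1$, and $\frac{d\Xi}{d\sigma}(d-1)=-\mathsf p(S)$.
\item If $m=n$, that pole is at $d$. It contributes nothing, because $\Xi(d)=0$.
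\end{itemize}
In every case $J=(4\pi)^{1-d}\,\Gamma(d-1)\,\mathsf p(S)\,Z_P^\natural(H)+o(1)$.

Finally, \eqref{eq:classical} and the normalization of $W^*_{M,p}$ give
\[
\mathsf n(M)=\frac{2}{\kappa_{d-2}}\,\frac{\Pi_{d-2}(0)}{D^{\lfloor r/2\rfloor}\det M}\prod_pW^*_{M,p}(d/2-1).
\]
Substitute this and Lemma \ref{lem:minus1} into \eqref{eq:cuspint}, and use $D^{r/2-\lfloor r/2\rfloor}=D_d^{1/2}$. The result is \eqref{eq:B} with $H$ in place of $H_0$.
\end{proof}

\section{Heights}\label{sec:heights}

Cycles have rational coefficients, dimensions are absolute, and degrees are stacky. We use the intersection theory of \cite[\S20.1]{Fu} and \cite{Vi}. Over the localization $\OO_{(\pp)}$ at a prime $\pp$, we may compute degrees after adding level structure prime to $\pp$. For deep enough level, $\MM$ becomes a scheme and a given special cycle becomes a disjoint union of closed subschemes. We then write $\ZZ(x)$ for the branch of a special divisor along which $x$ deforms.

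\subsection{Special cycles}
The stack $\MM$ classifies pairs $(A_0,A)$ of quasi-polarized abelian schemes with $\OO$-action, of signatures $(1,0)$ and $(n-1,1)$. Let $\ZZ(M)\to\MM$ be the finite unramified stack of isometric maps $M\to\Hom_\OO(A_0,A)$. Then $\ZZ(T)=\ZZ(M)$. It is empty unless $M$ is integral and positive definite. Its generic fiber is smooth of dimension $d-1$. It is proper over $\OO$ if $d\le1$. Indeed, $A$ then contains $A_0^{n-1}$ up to isogeny, while a nonzero torus with $\OO$-action has dimension at least $2$.

Write $\OO=\Z[\varpi]$ and $\jmath=\varpi\otimes1-1\otimes\varpi\in\OO\otimes\OO_\MM$. By the signature, wedge and spin conditions \cite[\S6]{RSZ}, $\jmath$ has rank one on $\Lie A$ at every point. Since $\MM$ is reduced, $\jmath\Lie A$ is a line subbundle. The Hodge filtration of $A_0$ is $\Fil A_0=\jmath H_1^{\rm dR}(A_0)$. The dual tautological bundle is
\[
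\EE^\vee=\underline{\Hom}(\Fil A_0,\ \jmath\Lie A).
\]
Over $\C$, each $x\in L$ defines a section $s_x$ of $\EE^\vee$. The metric is given by $\|s_x\|^2=4\pi e^{\gamma_0}R(x,z)$. With this normalization, Theorem \ref{thm:B} for $d=1$ gives the same heights as \cite{C4}.

Consider a square-zero thickening over $\MM$ with ideal $I$, and a special homomorphism $x$ defined modulo $I$. By Grothendieck--Messing theory, $x$ lifts if and only if the induced map $\Fil A_0\to\Lie A$ vanishes. This map is an element $\obs(x)\in I\otimes\EE^\vee$. It is additive in $x$, and
\begin{equation}\label{eq:obs}
\obs(ax)=\bar a\obs(x)\qquad(a\in\OO).
\end{equation}
This has two consequences.
\begin{itemize}
\item For $t>0$, the stack $\ZZ(t)$ is \'etale locally a Cartier divisor in $\MM$, and $\obs$ identifies its normal bundle with $\EE^\vee$.
\item If $M\subseteq M'$ has finite index and $(M'/M)_{\bar\pp}=0$, then the closed immersion $\ZZ(M')\to\ZZ(M)$ is also open over $\OO_{(\pp)}$.
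\end{itemize}

Define the virtual class using the Segre class:
\[
[\ZZ(M)]=\big\{(1+c_1(\EE^\vee))^r\cap s(\ZZ(M),\MM)\big\}_d\in\mathrm{CH}_d(\ZZ(M)).
\]
Suppose that $x_1,\dots,x_r\in M$ form a basis locally at $\bar\pp$. By \cite[Proposition 6.1]{Fu}, over $\OO_{(\pp)}$ this class is the part of the refined product $\ZZ(x_1)\cdots\ZZ(x_r)$ supported on $\ZZ(M)$. So it agrees with the class defined by derived tensor products in \cite{C13}.

\subsection{Compactification}
We use two results of Madapusi Pera \cite[Theorem 3 and Corollary 4.1.11]{MP}. They apply at each prime after adding auxiliary level structure.
\begin{itemize}
\item[(M1)] The coarse space of $\MM$ has a normal projective minimal compactification $\MM^{\min}$, to which a power of the Hodge bundle extends. In our case the boundary is finite over $\OO$.
\item[(M2)] The geometric special and generic fibers of $\MM$ have the same connected components. Since $\MM$ is smooth, every vertical divisor is therefore pulled back from the rings of integers of the fields of constants of its components. The same holds with level structure, away from the primes dividing the level.
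\end{itemize}

On the generic fiber, the Hodge filtration shows that the Hodge bundle of $A$ differs from $\EE^2$ by a flat line bundle with finite monodromy. By (M2) and finiteness of class groups, suitable powers of the two bundles are isomorphic on $\MM$. So $\EE$ extends to $\MM^{\min}$ as a $\Q$-line bundle. Near a complex cusp, the extension of $\EE^\vee$ is generated by $s_e$, and $\|s_e\|^2$ is a constant times $1/h$.

For a vertical cycle $\YY$ of dimension $k$ over $\pp$, let $\hgt(\YY)$ be $\log N\pp$ times the degree of $c_1(\EE^\vee)^k$ on the closure of its image in $\MM^{\min}$. By (M1), this respects rational equivalence of vertical cycles if $k\ge1$, and $\hgt(c_1(\EE^\vee)\cap\YY)=\hgt(\YY)$ if $k\ge2$. On proper substacks the same statements hold for $k=0$ and $k=1$ respectively.

For horizontal cycles, fix a smooth function $\chi$ with $\chi(t)=t$ for $t\le0$ and $\chi$ constant for $t\ge1$. In the formula for the metric near each cusp, replace $\log h$ by $\log H+\chi(\log(h/H))$. The new metric extends over the cusps. Let $\hgt_H(\YY)$ be the height \cite{BGS} of the closure of $\YY$ with respect to $\EE^\vee$ with this metric. Put $\hgt(\YY)=\lim_{H\to\infty}\hgt_H(\YY)$.

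\begin{lemma}\label{lem:induction}
Let $\YY$ be a horizontal component of $\ZZ(M)$.
\begin{enumerate}
\item The limit $\hgt(\YY)$ exists, and the closure of the generic fiber of $\YY$ has degree $\int_{\YY_\C}\Omega^{d-1}$.
\item Let $\psi$ be a nonzero rational section of $\EE^k$ on $\YY$ whose horizontal divisor is supported on special cycles of rank $r+1$. If $d=2$, assume that $\log\|\psi\|=O(\log h)$ at the cusps. Then
\[
-k\hgt(\YY)=\hgt(\dv\psi)-\int_{\YY_\C}\log\|\psi\|^2\,\Omega^{d-1}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
This is standard for $d=1$, so let $d\ge2$. Then $\YY_\C$ is a union of ball quotients of dimension $d-1$, and the region $\{h\ge H\}$ in it has volume $O(H^{1-d})$. The Chern form of the modified metric is bounded by a multiple of $-\Omega$, uniformly in $H$. This gives the degree. By the formula for a change of metric, it also gives $\hgt_{H'}(\YY)-\hgt_H(\YY)=O(H^{1-d})$ for $H\le H'\le2H$. This proves (1).

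For (2), the divisor of $\psi$ on the closure of $\YY$ has no component in the boundary. This follows from (M1) if $d\ge3$, and from the hypothesis if $d=2$. So the formula holds for each modified metric. The section $\psi$ is meromorphic on a complex toroidal compactification, so the mean of $|\log\|\psi\||$ over a horosphere is $O(h)$. Hence modifying the metric changes the integral by $O(H^{2-d})$ if $d\ge3$, and by $O(H^{-1}\log H)$ if $d=2$. Now let $H\to\infty$.
\end{proof}

Every integral substack of $\ZZ(M)$ of dimension $d+1$ is vertical. So $\Ht(M)=\hgt([\ZZ(M)])$ is well defined. It is zero if $\ZZ(M)$ is empty.

\subsection{Excess intersections}
Let $M$ be positive definite and integral, with $d\ge1$. For $t>0$, orthogonal projection to $M_F$ gives a decomposition
\[
\ZZ(M)\times_\MM\ZZ(t)=\coprod_{b\in M^*,\ u=t-Q(b)\ge0}\ZZ(M_{b,u}).
\]
Let $i_{b,u}^!$ be the corresponding component of the Gysin map of $\ZZ(t)\to\MM$. For an integral $d$-dimensional substack $\YY\subseteq\ZZ(M)$, put
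\[
\hgt_{b,u}(\YY)=\begin{cases}\hgt(\YY)&\text{if }u=0\text{ and }\YY\subseteq\ZZ(M_b),\\ \hgt(i^!_{b,u}\YY)&\text{otherwise.}\end{cases}
\]
The first line also defines $\hgt_{0,0}=\hgt$. In the second line, $i^!_{b,u}\YY$ is a well defined cycle if $\YY$ is horizontal, and a vertical class if $\YY$ is vertical. For vertical $\YY$ and $t>0$, the second formula is valid in both cases, because the normal bundle is $\EE^\vee$. So $\hgt_{b,u}$ is well defined on $\mathrm{CH}_d(\ZZ(M))$.

\begin{lemma}\label{lem:excess}
We have
\[
\hgt_{b,u}([\ZZ(M)])=\begin{cases}\Ht(M_{b,u})&u>0,\\ \Ht(M_b)+\log[M_b:M]\cdot\vol(M_b)&u=0.\end{cases}
\]
\end{lemma}
\begin{proof}
If $u>0$, the description by refined products gives $i^!_{b,u}[\ZZ(M)]=[\ZZ(M_{b,u})]$. The case $b=u=0$ is trivial. So let $u=0$ and $b\ne0$.

Write $[\ZZ(M)]=[\ZZ(M_b)]+\mathcal R$. The generic fiber of $\ZZ(M_b)$ is open and closed in that of $\ZZ(M)$. So $i^!_{b,0}\mathcal R$ is a vertical class, and we must compute its height. Let $\mathfrak a$ be the annihilator of the cyclic module $M_b/M$, and work over $\OO_{(\pp)}$. If $\bar\pp\nmid\mathfrak a$, then $\ZZ(M_b)$ is open and closed in $\ZZ(M)$, and there is no contribution.

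Suppose $\bar\pp\mid\mathfrak a$. Choose $x_1,\dots,x_{r-1}\in M$ and $a\in\mathfrak a$ such that $(x_1,\dots,x_{r-1},b)$ and $(x_1,\dots,x_{r-1},ab)$ are bases of $M_b$ and $M$ locally at $\bar\pp$. Write $\ZZ(ab)=\ZZ(b)+\mathcal C$. Here $\mathcal C$ is an effective Cartier divisor, as with Terstiege's difference divisors \cite{Te}. By \eqref{eq:obs}, its restriction to $\ZZ(b)$ is defined by $\bar a$. We have $\mathcal R=\ZZ(x_1)\cdots\ZZ(x_{r-1})\cdot\mathcal C$ on $\ZZ(M)$. Intersections with divisors commute, with supports, so
\[
i^!_{b,0}\mathcal R=\dv(\bar a)\cdot[\ZZ(M_b)]\qquad\text{in }\mathrm{CH}_{d-1}(\ZZ(M_b)\otimes\OO/\pp).
\]
Vertical components of $[\ZZ(M_b)]$ contribute zero here. By flatness and Lemma \ref{lem:induction}(1), the horizontal ones contribute $\operatorname{ord}_\pp(\bar a)\log N\pp\cdot\vol(M_b)$. Summing over $\pp$ gives $\log N\mathfrak a\cdot\vol(M_b)$, and $N\mathfrak a=[M_b:M]$.
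\end{proof}

\section{Borcherds products}\label{sec:borcherds}

In this section $n\ge6$, and $M$ is positive definite and integral with $d\ge1$. We use the notation of Section \ref{sec:FJ}. For any positive definite lattice $M'$ of rank at most $n$, put
\[
\delta(M')=\Ht(M')-\partial A(M').
\]
Let $E_2$ be the quasi-modular Eisenstein series of weight $2$, and let $\mathrm M_k$ be the space of modular forms of weight $k$ for $SL_2(\Z)$. Let $\mathcal F_U$ be the standard fundamental domain cut off at $v\le U$, with its hyperbolic measure.

\subsection{Integrals of theta lifts}
At a point of $\ZZ(M)_\C$ we have $M\subset L$ and $z\subset W_\R$, where $W=M^\perp\subseteq V$. Put
\[
\Theta_\mu(\tau,z)=v\sum_{w\in W,\ \mu+w\in L}q^{Q(w)}e^{-4\pi vR(w,z)} .
\]
The vector $\Theta=(\Theta_\mu)$ has weight $d-2$ and type $\rho$. Let $\mathbf f$ be weakly holomorphic of weight $2-d$ and type $\rho^\vee$, with components $\mathbf f_\mu=\sum_uc(\mu,u)q^u$. Its regularized theta lift is given, for almost all $z$ and any $U\ge1$, by
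\begin{equation}\label{eq:lift}
\Phi_{\mathbf f}(z)=\int_{\mathcal F_U}\langle\mathbf f,\Theta\rangle-\log U\sum_{\mu\subset L}c(\mu,0)+\sum_\mu\sum_{w\ne0}c(\mu,-Q(w))\,\Gamma\big(0,4\pi UR(w,z)\big).
\end{equation}
Here $\Gamma(0,x)=\int_1^\infty e^{-xt}\,dt/t$, and $w$ runs over the same vectors as in $\Theta_\mu$.

The next proof follows the method of Kudla \cite{Ku03} and Bruinier--Yang \cite{BY}. We include it because it must also cover non-compact curves.

\begin{proposition}\label{prop:integral}
If $d=2$, assume that $\CT[E_2\langle\mathbf f,\mathbf c\rangle]=0$ for every $\rho$-invariant vector $\mathbf c$; in that case $\Phi_{\mathbf f}=O(\log h)$ at the cusps. For every $d\ge1$,
\[
-\int_{\ZZ(M)_\C}\Phi_{\mathbf f}\,\Omega^{d-1}=\sum_{\mu}\sum_{u\ge0}c(\mu,-u)\,\partial A(M_{\mu,u})+\sum_\mu c(\mu,0)\log[M_\mu:M]\vol(M_\mu).
\]
\end{proposition}
\begin{proof}
Let $\mathsf L=-2iv^2\partial_{\bar\tau}$. For $g$ of weight $d$ and type $\rho$, Stokes' theorem shows that $\int_{\mathcal F_U}\langle\mathbf f,\mathsf Lg\rangle$ is the constant Fourier coefficient of $\langle\mathbf f,g\rangle$ at $v=U$. If $d=2$, we apply this to $g=(E_2-\frac3{\pi v})\mathbf c$. The hypothesis then gives
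\begin{equation}\label{eq:admissible}
\lim_{U\to\infty}\int_{\mathcal F_U}\langle\mathbf f,\mathbf c\rangle=0\qquad\text{for every invariant vector }\mathbf c.
\end{equation}

(\textit{Step 1: Growth at the cusps}) Poisson summation along the isotropic line gives $\Theta=O(h)$, locally uniformly in $\tau$. This is integrable if $d\ge3$. If $d=2$, Poisson summation gives $\Theta=h\mathbf c+O(e^{-\epsilon h})$ with $\mathbf c$ constant, and $\mathbf c$ is invariant by modularity. In the same way, the last sum in \eqref{eq:lift} is $Ch/U+O(\log h)$, with $C$ independent of $U$. So the coefficient of $h$ in $\Phi_{\mathbf f}$ is $\int_{\mathcal F_U}\langle\mathbf f,\mathbf c\rangle+C/U$. It is independent of $U$, so it is zero by \eqref{eq:admissible}.

If $d=2$, we interpret each integral over $\ZZ(M)_\C$ below as the constant term, in $\log H$, of the integral over $\{h\le H\}$ as $H\to\infty$.

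(\textit{Step 2: The theta integral}) Put $\mathcal I(\tau)=\int_{\ZZ(M)_\C}\Theta\,\Omega^{d-1}$. The space $\ZZ(M)_\C$ is a finite union of Shimura varieties for $U(W)$. The terms with $w=0$ integrate to $v\vol(M_\mu)$, which is $-v\,\mathbf a_\mu(0)$ by Proposition \ref{prop:nondeg}. Siegel's formula for $W$ shows that $\kappa_{d-1}\mathcal I$ has the same non-constant Fourier coefficients as $-\Eis_{d-2}(\tau,1;\mathbf a(0))$. As in \eqref{eq:siegel}, this needs no convergence condition on $W$.

We also have $\mathsf LG=s\Eis_{d-2}(\tau,s+1;\mathbf a(s))$. By \eqref{eq:const},
\[
\mathcal I=-\kappa_{d-1}^{-1}\,\mathsf LG'(\tau,0)+\mathbf c_0 ,
\]
where $\mathbf c_0$ is an invariant vector, equal to zero unless $d=2$.

(\textit{Step 3: Integrate}) We integrate \eqref{eq:lift} term by term. By Stokes and \eqref{eq:admissible}, the first term gives
\[
-\kappa_{d-1}^{-1}\sum_{\mu,u}c(\mu,-u)\,G'_{\mu,u}(U,0)+o(1)\qquad(U\to\infty).
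\]
The second gives $\log U\sum_\mu c(\mu,0)\,\mathbf a_\mu(0)$. In the third, the vectors with $Q(w)=u\ne0$ give $c(\mu,-u)$ times
\[
\int_U^\infty\mathcal I_{\mu,u}(v)\,\frac{dv}{v^2}=\kappa_{d-1}^{-1}\big(G'_{\mu,u}(U,0)-G'_{\mu,u}(\infty,0)\big).
\]
The sum over $u$ converges absolutely, because $c(\mu,-u)$ grows subexponentially as $u\to-\infty$. The isotropic vectors unfold to integrals of $\sum_wc(\mu,0)\,\Gamma(0,4\pi U\|w\|^2/h)$ against $h^{-d}dh$, one for each cusp. Rescaling $h$ shows that they contribute $O(U^{1-d}\log U)$.

Add these terms, let $U\to\infty$, and apply Proposition \ref{prop:FJ}. The result follows, since $\mathbf a'_\mu(0)=\partial A(M_\mu)+\log[M_\mu:M]\vol(M_\mu)$.
\end{proof}

\subsection{Linear relations}
Borcherds products were used to compute arithmetic volumes in \cite{BBK,Ho,BH}. Our treatment of the branches containing a given cycle is modeled on the adjunction formula of \cite{BHY}.

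Call a weakly holomorphic form $f=\sum c_f(t)q^t$ of weight $2-n$ for $SL_2(\Z)$ \emph{admissible} if its coefficients are rational and $\CT[fE_2g]=0$ for all $g\in\mathrm M_{n-2}$.

\begin{proposition}\label{prop:relation}
For each admissible $f$ there is a real number $C_f$, independent of $M$, such that
\[
\CT\Big[f\sum_\mu\theta_\mu\sum_{u\ge0}\delta(M_{\mu,u})\,q^u\Big]=C_f\vol(M).
\]
\end{proposition}
\begin{proof}
We may replace $f$ by a multiple. Each $L$ is an even unimodular quadratic lattice of signature $(2n-2,2)$. Restrict to $\mathcal D$ the square of the product in \cite[Theorem 13.3]{Bo98}. This gives a meromorphic section $\Psi$ of $\EE^{c_f(0)}$ on $\MM_\C$ with divisor $\sum_{t>0}c_f(-t)\ZZ(t)_\C$. Away from the special divisors, $-\log\|\Psi\|^2=\Phi+C_\infty$ with $C_\infty$ locally constant, where
\[
\Phi(z)=\int_{\mathcal F_1}f\cdot v\sum_{x\in L}q^{Q(x)}e^{-4\pi vR(x,z)}+\sum_{x\in L,\ R(x,z)\ne0}c_f(-Q(x))\,\Gamma\big(0,4\pi R(x,z)\big).
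\]
This formula defines $\Phi$ at every point. Its restriction to $\ZZ(M)_\C$ is $\Phi_{\mathbf f}$, with $\mathbf f_\mu=f\theta_\mu$. If $d=2$ and $\mathbf c$ is invariant, then $\langle\theta,\mathbf c\rangle\in\mathrm M_{n-2}$. So Proposition \ref{prop:integral} applies to $\mathbf f$.

The complex boundary has codimension at least $2$. So $\Psi$ is algebraic, and it is determined by its divisor up to a locally constant factor. After changing $C_\infty$, we may assume that $\Psi$ is defined over $F$. On $\MM$ we then have
\[
\dv\Psi=\sum_{t>0}c_f(-t)\ZZ(t)+\mathcal V,
\]
with $\mathcal V$ vertical, and hence of the form described in (M2).

Let $\YY$ be a horizontal component of $\ZZ(M)$. Let $\widetilde M$ be the lattice of those $b\in M_F$ which are homomorphisms on $\YY$. For each nonzero $b\in\widetilde M$, choose a local equation $f_b$ of the branch $\ZZ(b)$. Let $\bar f_b$ be its class in the conormal bundle $\EE$. Then
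\[
\Psi_\YY=\Big(\Psi\prod_{b\ne0}f_b^{-c_f(-Q(b))}\Big)\Big|_\YY\otimes\bigotimes_{b\ne0}\bar f_b^{\,c_f(-Q(b))}
\]
is independent of the choices. It is a nonzero rational section of $\EE^k$ on $\YY$, where $k=\sum_{b\in\widetilde M}c_f(-Q(b))$. Its divisor is the intersection of $\YY$ with the remaining branches and with $\mathcal V$. Since $\Gamma(0,4\pi R(b,z))=-\log\|s_b\|^2+o(1)$ near $\ZZ(b)$, we have $-\log\|\Psi_\YY\|^2=\Phi_{\mathbf f}+C_\infty$. Lemma \ref{lem:induction} now gives
\[
0=\sum_{b\in M^*}\sum_{u\ge0}c_f(-Q(b)-u)\hgt_{b,u}(\YY)+\hgt(\mathcal V\cdot\YY)+\int_{\YY_\C}(\Phi_{\mathbf f}+C_\infty)\,\Omega^{d-1}.
\]
The same identity holds for vertical $\YY$ of dimension $d$, because $\OO(\dv\Psi)\cong\EE^{c_f(0)}$. In that case the last two terms vanish. So the identity holds for $[\ZZ(M)]$.

The terms involving $\mathcal V$ and $C_\infty$ form a linear combination of the volumes of $\ZZ(M)_\C$ over the components of $\MM_\C$, with coefficients independent of $M$. These volumes are all equal. Indeed, $\ZZ(M)_\C$ is a union of Shimura varieties for $U(W)$, components are detected by the determinant, and $\det\colon U(W)\to U(1)$ is surjective on finite ad\`elic points. So these terms equal $-C_f\vol(M)$ for a constant $C_f$.

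Finally, insert Lemma \ref{lem:excess} and Proposition \ref{prop:integral}. The terms with $\log[M_\mu:M]$ cancel, and what remains is the claim.
\end{proof}

When $2$ is inert we need a refinement for $d=1$. Let $\ell\nmid2D$ be a prime at which $M$ is self-dual, and let $K$ be a power of $\ell$. Put $\mathcal B=K^{-1}M_\ell/KM_\ell$. Then $K^{-1}M^*/KM=\mathcal B\oplus M^*/M$ as discriminant forms. Let $\theta_{\beta\mu}$ be the theta series of the coset $(\beta,\mu)$.

\begin{proposition}\label{prop:level}
Let $d=1$. Let $f=(f_\beta)$ be weakly holomorphic of weight $2-n$ for the dual Weil representation of $\mathcal B$, with rational coefficients. There is a real number $C_f$, depending on $M$ only through $M_\ell$, such that
\[
\CT\Big[\sum_{\beta,\mu}f_\beta\,\theta_{\beta\mu}\sum_{u\ge0}\delta(M_{\mu,u})\,q^u\Big]\equiv C_f\vol(M)\pmod{\Q\log\ell}.
\]
\end{proposition}
\begin{proof}
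Let $\MM'\to\MM[1/\ell]$ be the finite \'etale cover classifying isometric maps
\[
\iota\colon M_\ell/K^2M_\ell\to\Hom_\OO(A_0[K^2],A[K^2]).
\]
At a complex point, lift $\iota$ to an isometric map $M_\ell\to L_\ell$. Let $L'\subset L$ be the sublattice of $\ell$-power index with $L'_\ell=K\iota(M_\ell)\oplus\iota(M_\ell)^\perp$. Its discriminant form is $\mathcal B$, independently of the lift. Borcherds' theorem for $L'$ gives a rational section of a power of $\EE$ on $\MM'$. Up to vertical components, its divisor is $\sum c_f(\beta,-t)\ZZ(t,\beta)$. Here $\ZZ(t,\beta)$ classifies the elements of $\Hom_\OO(A_0,A)[1/\ell]$ of norm $t$ which lie $\ell$-adically in the coset $\beta$.

The map $\ZZ(M)[1/\ell]\to\MM$ lifts tautologically to $\MM'$, and on it $L'^*=L+K^{-1}M$. Subtracting elements of $K^{-1}M$ gives
\[
\ZZ(M)[1/\ell]\times_{\MM'}\ZZ(t,\beta)=\coprod_\mu\ \coprod_{b\in(\beta,\mu),\ Q(b)\le t}\ZZ(M_{\mu,t-Q(b)})[1/\ell].
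\]
For the same reason, the theta lift of $f$ restricts to $\Phi_{\mathbf f}$, with $\mathbf f_\mu=\sum_\beta f_\beta\theta_{\beta\mu}$. The proof of Proposition \ref{prop:relation} now applies at infinity and at all primes not dividing $\ell$. The stack $\ZZ(M)$ is proper, and the primes above $\ell$ contribute rational multiples of $\log\ell$ to every term.
\end{proof}

\section{Arithmetic Siegel--Weil}\label{sec:main}

\subsection{Co-rank \texorpdfstring{$0$}{0}}
We continue to assume $n\ge6$.

\begin{lemma}\label{lem:weight}
Let $g\in\R[[q]]$ be a modular form of weight $k<n$ for a congruence subgroup. If $\CT[fg]=0$ for all admissible $f$, then $g=0$.
\end{lemma}
\begin{proof}
By Serre duality \cite[Theorem 3.1]{Bo99}, $g$ lies in $\mathrm M_n+E_2\mathrm M_{n-2}$. The ring of quasi-modular forms is graded by weight.
\end{proof}

\begin{proposition}\label{prop:rankn}
We have $C_f=0$ in Proposition \ref{prop:relation}, and $\delta(M')=0$ for every positive definite lattice $M'$ of rank $n$.
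\end{proposition}

Step 3 below combines two known ideas. The use of global modularity to prove local identities is due to W.~Zhang \cite{Zh}, and was applied to special cycles in \cite{Luo,Li}. The induction by an uncertainty principle is that of Li--Zhang \cite{LZ}.

\begin{proof}
(\textit{Step 1: Known cases}) Let $M'$ be integral and positive definite of rank $n$. The set of primes at which $M'_F$ and $V$ are not isometric is nonempty, and all of its members are nonsplit. If it has more than one element, then $\ZZ(M')$ is empty and $\partial A(M')=0$.

Suppose that this set is $\{p\}$. Then $\ZZ(M')$ is supported over $p$, and $\delta(M')\in\Q\log p$. A point of $\ZZ(M')$ is given by $A_0$ and a quasi-isogeny $A_0\otimes M'\to A$. This amounts to a self-dual lattice containing $M'_\ell$ for each $\ell\ne p$, together with a $p$-divisible group. The number of such lattices is $W^*_{M',\ell}(0)$ \cite[\S7.3]{C4}. So
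\[
\Ht(M')=\frac{h_F}{w_F}\,\mathrm{Int}_p(M')\prod_{\ell\ne p}W^*_{M',\ell}(0),
\]
where $\mathrm{Int}_p(M')$ is $\log N\pp$ times the intersection number on the Rapoport--Zink space. For odd $p$, the theorems \cite[Theorem 1.2.1]{LZ} and \cite[Theorem 2.7]{LL} say that $\mathrm{Int}_p(M')=W^{*\prime}_{M',p}(0)$; see \cite[\S9.1]{C4} for the normalization. Hence $\delta(M')=0$ unless $p=2$ is inert.

If $2$ is inert, let $e(M')$ be the least valuation of the determinant of a direct summand of $M'_2$ of rank $n-1$. Suppose $p=2$ and $e(M')=0$. Then $M'_2\cong\langle1\rangle^{n-1}\oplus\langle2^a\rangle$ with $a$ odd. The $2$-divisible group of $A$ splits as $A_0[2^\infty]^{n-1}$ times the canonical lift of signature $(0,1)$. By \cite[Proposition 3.3]{Gr}, which allows residue characteristic $2$, the local cycle is a point of length $(a+1)/2$. So $\mathrm{Int}_2(M')=(a+1)\log2$. By \cite[\S4.5]{C4} we have $W^*_{M',2}(s)=2^{as}\sum_{i=0}^a(-2^{-2s})^i$, whose derivative at $0$ is also $(a+1)\log2$. Thus $\delta(M')=0$ whenever $e(M')=0$.

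(\textit{Step 2: The constant}) Choose a positive definite self-dual lattice $N$ of rank $n-2$ and an odd inert prime $p_0$. Put
\[
M^{(1)}=N\oplus\langle1\rangle,\qquad M^{(2)}=N\oplus\langle p_0\rangle .
\]
Both lattices are self-dual at $2$, and neither has a proper integral overlattice. Both embed in the sum of $N$ and a hyperbolic plane, so their volumes are nonzero. By Step 1, Proposition \ref{prop:relation} becomes
\[
\frac{\delta(M^{(i)})}{\vol(M^{(i)})}\,\CT[f\theta_{M^{(i)}}]=C_f\qquad(i=1,2).
\]
The two theta series are linearly independent and have weight $n-1$. Subtract the two equations and apply Lemma \ref{lem:weight}. We get $\delta(M^{(i)})=0$, and hence $C_f=0$.

(\textit{Step 3: The prime $2$}) Let $2$ be inert. Suppose that $\delta(M')\ne0$ for some $M'$ of rank $n$, and choose one with $e=e(M')$ minimal. Then $e>0$ and $\delta(M')\in\Q\log2$. By strong approximation, there is a surjection $M'\to\OO$ whose kernel $M$ has $\operatorname{ord}_2\det M=e$. Then $M'$ is one of the lattices $M_{\mu,u}$. Write $\mu_2$ for the $2$-primary part of $\mu\in M^*/M$. We claim that
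\begin{equation}\label{eq:support}
\delta(M_{\mu,u})=0\qquad\text{if }u>0\text{ and }\mu_2\ne0 .
\end{equation}

To see this, put $J=(M_{\mu,u})_2$. Its direct summands of rank $n-1$ are the lattices $w^\perp$ for primitive $w\in J^*$, and $\det(w^\perp)=Q(w)\det J$ up to a unit. Suppose $e(M_{\mu,u})=e$. Then $M_2=w^\perp$ for a vector $w\in J^*$ whose norm has least valuation. Since $F_2/\Q_2$ is unramified, polarization gives $(w,J^*)\subseteq Q(w)\OO_2$. So $w/Q(w)\in J$, and $M_2$ is an orthogonal summand of $J$. This means $\mu_2=0$. Hence $\mu_2\ne0$ implies $e(M_{\mu,u})<e$, and \eqref{eq:support} follows by minimality.

Choose $\ell\nmid2D|M^*/M|$. Apply Proposition \ref{prop:level} first to $M^{(1)}$, which is isomorphic to $M$ at $\ell$. By Steps 1 and 2, it gives $C_f\in\Q\log\ell$. Next choose a $\Q$-linear map $\mathrm{pr}\colon\R\to\Q$ with $\mathrm{pr}(\log2)=1$ and $\mathrm{pr}(\log\ell)=0$. Put
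\[
\mathbf d_\mu=\sum_{u\ge0}\mathrm{pr}\big(\delta(M_{\mu,u})\big)\,q^u .
\]
By Proposition \ref{prop:level} for $M$, the vector $(\sum_\mu\theta_{\beta\mu}\mathbf d_\mu)_\beta$ pairs to zero with every $f$ that has rational coefficients. By \cite[Theorem 3.1]{Bo99} and \cite{McG}, it is a modular form of weight $n$ for the Weil representation of $\mathcal B$.

Choose representatives $b_\mu\in M^*$, and let $\beta_\mu$ be the image of $b_\mu$ in $\mathcal B$. Then
\[
\theta_{\beta_\mu\mu'}=1_{\mu=\mu'}\,q^{Q(b_\mu)}+O(q^{\epsilon K^2})
\]
for large $K$ and some fixed $\epsilon>0$. So for large $K$ the columns of the matrix $(\theta_{\beta\mu})$ are linearly independent. It follows that $\mathbf d=(\mathbf d_\mu)$ is a meromorphic modular form of weight $1$ and type $\rho$.

By \eqref{eq:support}, $\mathbf d_\mu$ is constant when $\mu_2\ne0$, and so it is zero. Thus $\mathbf d$ is supported on $\{\mu_2=0\}$. By the transformation law under $\tau\mapsto-1/\tau$, so is its finite Fourier transform. That transform is also invariant under translation by $(M^*/M)_2$, which is nonzero because $e>0$. Hence $\mathbf d=0$. This gives $\delta(M')=0$, a contradiction.
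\end{proof}

\subsection{Main theorems}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Both sides vanish unless $M$ is integral. First let $n\ge6$. We use induction on $d$, and for fixed $d$ induction on $|M^*/M|$. The case $d=0$ is Proposition \ref{prop:rankn}.

Let $d\ge1$. By the inductive hypothesis, $\delta(M_{\mu,u})=0$ for every $(\mu,u)\ne(0,0)$ with $u\ge0$. Since $C_f=0$, Proposition \ref{prop:relation} gives $\CT[f\cdot\delta(M)\theta_M]=0$ for all admissible $f$. The form $\theta_M$ is nonzero and has weight $r<n$. So $\delta(M)=0$ by Lemma \ref{lem:weight}.

Now let $n=2$, and use subscripts to indicate $n$. Choose a positive definite self-dual lattice $N$ of rank $4$. An isometric map $N\to\Hom_\OO(A_0,A)$ splits off $A_0\otimes N$ as a factor of $A$, so $\ZZ_6(N)\cong\MM_2$. This stack has the expected dimension. Hence the induced isomorphism $\ZZ_6(N\oplus M)\cong\ZZ_2(M)$ respects virtual classes. The map $\MM_2\to\MM_6$ extends to a finite map of minimal compactifications and respects $\widehat\EE$. So $\Ht_2(M)=\Ht_6(N\oplus M)$. We also have $A_2(M,s)=A_6(N\oplus M,s)$, by \eqref{eq:A} and the cancellation of self-dual summands in \cite[\S4.5]{C4}.
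\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Propositions \ref{prop:nondeg} and \ref{prop:cusps} to the three terms of \eqref{eq:current}. This proves (1), with
\[
I(T,y)=\kappa_d^{-1}A(M,0)\big(\omega'(S,0)+\omega(S,0)\log Y\big)+B(T,y).
\]
Here we used that $\omega(S,0)=1_{S>0}$, and that $Y=1$ if $d=0$. By Theorem \ref{thm:B},
\[
\Ht(M)=\kappa_d^{-1}A'(M,0)\,\omega(S,0).
\]
By Proposition \ref{prop:singular}, the sum of these two expressions is $\kappa_{n-m}^{-1}\,\mathsf E'_T(y,0)$.
\end{proof}

\end{document}
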